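\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RW}{\overline{\mathcal{W}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Edges, vertices and the relaxed Willmore energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the $L^1$ lower semicontinuous envelope of the Willmore energy of smooth sets in $\R^3$. In the plane a single corner makes the relaxed elastic energy infinite. We prove that in space every set with smooth edges has finite relaxed energy. Among such sets with at least one edge the least energy is $12\pi$, attained exactly by lenses such as the half-ball. We then characterize the polyhedra of finite relaxed energy: the link of every vertex must be the odd part of a balanced geodesic network on the sphere. This condition turns out to be arithmetic. A $2$-adic argument shows that it fails for the cube and for almost every parallelepiped, and yet it holds for a dense set of parallelepipeds.
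\end{abstract}

\section{Introduction}

A \emph{smooth set} is a bounded open set $E\subset\R^3$ whose boundary is a smooth embedded surface, possibly disconnected and of any genus. Its \emph{Willmore energy} is
\[
\W(\partial E):=\frac14\int_{\partial E}|H|^2\,\mathrm{d}\mathcal{H}^2\,,
\]
where $H$ is the trace of the second fundamental form, so that a round sphere has energy $4\pi$. The \emph{relaxed Willmore energy} of a bounded measurable set $E$ is
\begin{equation}\label{eq:relaxed}
\RW(E):=\inf\Big\{\liminf_{n\to\infty}\W(\partial E_n)\;\Big|\;E_n\text{ smooth sets},\ \chi_{E_n}\to\chi_E\text{ in }L^1(\R^3)\Big\}\,.
\end{equation}

The functional $\W$ goes back to the work of Germain and Poisson on elastic plates. It is the two-dimensional counterpart of the elastic energy of curves, and it is used in models for membranes and in image reconstruction. Minimizing sequences in such models converge only weakly, which leads to~\eqref{eq:relaxed}. The first question about this functional is which singular sets it allows.

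In the plane the answer is known. Bellettini, Dal Maso and Paolini~\cite{BDP} showed that sets of finite relaxed elastic energy are bounded by systems of $H^2$ curves, parts of which may be invisible because they are covered an even number of times. Complete descriptions were given in~\cite{BM04,BM07}. Cusps may occur, but corners may not, and polygons have infinite energy even if the approximating curves are allowed to cross~\cite{Poz}. Del Nin, Pluda and Pozzetta~\cite{DPP} computed the relaxation of the elastic energy on networks with assigned angles. They presented networks as a tractable case of the problem of extending curvature functionals to singular sets, and found that the admissible limits are selected by conditions in which the curvature does not appear.

Much less is known in space. The relaxed energy agrees with $\W$ on smooth sets by a theorem of Sch\"atzle~\cite{Sch}, see also~\cite{AM}, and the relaxation for graphs is studied in~\cite{DGR,GG}. As observed in~\cite{MN}, the planar description by finitely many parametrized pieces is not available. To our knowledge it was not known whether a set with an edge, or a polyhedron, can have finite relaxed energy. We answer both questions. In neither case is the answer the one suggested by the plane.

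\smallskip

\textbf{A model problem: the half-ball}

\smallskip

The boundary of a half-ball consists of two sheets which meet along a circle, where their unit conormals do not add up to zero. One can restore the balance by attaching to the circle two more spherical caps, each counted twice. The six sheets have total energy $12\pi$, and the doubled caps enclose no volume. In the plane a junction of this kind cannot be smoothed with bounded energy. In space it can be replaced by a thin periodic minimal surface with six wings, bent along the circle. The genus diverges as the period tends to zero, but the energy spent near the circle vanishes.

The same mechanism works along every smooth edge. Sets with smooth edges and lenses are defined in Definition~\ref{def:edges}.

\begin{thm}[Edges]\label{thm:edges}
Every set $E\subset\R^3$ with smooth edges is the $L^1$ limit of smooth sets which lie in a fixed ball and have uniformly bounded area and mean curvature. In particular $\RW(E)<\infty$. If $E$ has at least one edge, then
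\[
\RW(E)\ge 12\pi\,,
\]
with equality if and only if $E$ is a lens.
\end{thm}

\textbf{Vertices and geodesic networks}

\smallskip

At a vertex the invisible sheets coming from different edges have to fit together. If we intersect them with a small sphere, this becomes a problem on networks. A finite sum of great circle arcs with positive integer multiplicities is \emph{balanced} if at every endpoint the unit tangents, counted with multiplicity, add up to zero. Its \emph{odd part} is the set of points covered an odd number of times. The \emph{link} of a vertex is the trace on $\Sph$ of the boundary of the tangent cone.

\begin{thm}[Polyhedra]\label{thm:poly}
For a polyhedron $P\subset\R^3$, not necessarily convex, the following are equivalent:
\begin{itemize}
\item[i)] $\RW(P)<\infty$;
\item[ii)] $P$ is the $L^1$ limit of smooth sets which lie in a fixed ball and have uniformly bounded area and Willmore energy;
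\item[iii)] the link of every vertex of $P$ is the odd part of a balanced geodesic network on $\Sph$.
\end{itemize}
\end{thm}

\textbf{An arithmetic obstruction}

\smallskip

Condition iii) puts no bound on the number of arcs or on their multiplicities, so one may expect that it can always be met. This is false, and the reason is arithmetic.

\begin{thm}\label{thm:arith}
Let $\theta_0:=\arccos\frac{7}{15}$.
\begin{itemize}
\item[i)] The cube has infinite relaxed Willmore energy.
\item[ii)] Almost every parallelepiped has infinite relaxed Willmore energy. So does the convex hull of almost every $n$-tuple of points, for each $n\ge4$.
\item[iii)] Every polyhedron whose face angles lie in $\Z\theta_0+\Z\pi$ has finite relaxed Willmore energy. Such polyhedra are dense among parallelepipeds.
\end{itemize}
\end{thm}

For example, the rhombohedron with face angles $\theta_0$ and $\pi-\theta_0$ is a limit of smooth sets with bounded Willmore energy, and almost none of the parallelepipeds close to it is. Hence no open or closed condition on the angles describes the domain of $\RW$. We do not compute $\RW$ on polyhedra, and we do not describe its domain among all sets. The questions left open are listed in Section~\ref{sec:side}.

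\smallskip

\textbf{Sources of the methods}

\smallskip

Invisible pieces of even multiplicity come from~\cite{BDP}. Our lower bounds rest on the Li--Yau inequality~\cite{LY} in the form given by Simon~\cite{Sim}, and on a theorem of White~\cite{Wh}. The periodic minimal surfaces are the saddle towers of Scherk and Karcher~\cite{Kar,PT}. Inserting bent towers along curves is the first step of the desingularization method of Kapouleas~\cite{Kap}, and we need only this step. The idea of applying a $2$-adic absolute value to a problem in real geometry is due to Monsky~\cite{Mon}. Valuations have also been used for polyhedral surfaces with prescribed edge lengths~\cite{CSW,GGLS,GP}, which are dual to balanced networks. Proposition~\ref{prop:integrality} is inspired by those arguments, but it allows the faces to change shape.

\smallskip

\textbf{Plan of the paper}

\smallskip

Section~\ref{sec:setting} contains the definitions and the results on varifolds that we use. In Section~\ref{sec:compact} we derive the necessary condition at vertices and the bound $12\pi$. Section~\ref{sec:towers} provides the saddle towers. In Section~\ref{sec:relax} we construct the recovery sequences and prove Theorems~\ref{thm:edges} and~\ref{thm:poly}. Section~\ref{sec:arith} is devoted to Theorem~\ref{thm:arith}, and Section~\ref{sec:side} to some final remarks.

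\section{Setting and definition of the problem}\label{sec:setting}

\subsection{Sets with edges and vertices}

We identify sets that differ by a null set. Every smooth closed embedded surface is the boundary of exactly one smooth set. By a diagonal argument $\RW$ is lower semicontinuous in $L^1$.

\begin{defn}[Smooth edges]\label{def:edges}
A bounded open set $E$ has \emph{smooth edges} if near each boundary point it is the image, under a smooth diffeomorphism, of a half-space or of a wedge with opening in $(0,2\pi)\setminus\{\pi\}$. The points of the second kind form finitely many smooth closed curves, the \emph{edges}. The components of the rest of $\partial E$ are the \emph{faces}. A \emph{lens} is a set with one edge, which is a circle, and two faces, each a spherical cap or a flat disc.
\end{defn}

\begin{defn}[Polyhedra]
A set $E$ has \emph{tangent cone} $K$ at $x$ if $(E-x)/r\to K$ in $L^1_{\mathrm{loc}}$ as $r\to0$. The \emph{link} of $K$ is the trace on $\Sph$ of its essential boundary. A \emph{polyhedron} is a finite union of tetrahedra. Its \emph{vertices} are the points whose tangent cone is not invariant under the translations along any line. The link of a vertex is a finite union of great circle arcs, whose lengths are the \emph{face angles}.
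\end{defn}

\subsection{Geodesic networks}

\begin{defn}[Networks]
A \emph{network} $\N$ is a finite formal sum of great circle arcs of $\Sph$ with positive integer multiplicities. Its length $\ell(\N)$ is counted with multiplicity. The \emph{imbalance} $F_p$ at $p\in\Sph$ is the sum, with multiplicity, of the unit tangents at $p$ of the arcs ending at $p$, each pointing into its arc. The network is \emph{balanced} if $F_p=0$ for all $p$. Its \emph{odd part} is the set of points covered an odd number of times, up to finitely many points.
\end{defn}

\begin{defn}[Admissible sets and cones]
A subset of $\Sph$ is \emph{admissible} if it is the odd part of a balanced network. A cone is admissible if its link is.
\end{defn}

Since balanced networks can be added, the symmetric difference of two admissible sets is admissible.

\begin{rem}\label{rem:halfcircle}
A half great circle is admissible. Indeed, add to it two half great circles of multiplicity two with the same endpoints, one on each side, both forming with it the angle $\arccos(-\frac14)$. Consequently the tangent cone of a polyhedron is admissible at every point that is not a vertex.
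\end{rem}

\subsection{Varifolds}

Let $V$ be an integral $2$-varifold in $\R^3$, with weight $\mu$, density $\Theta$ and mean curvature $H\in L^2(\mu)$. We say that $V$ is \emph{associated with} a set $E$ of locally finite perimeter if, up to $\mathcal{H}^2$-null sets, its multiplicity is odd exactly on the reduced boundary of $E$. We use the following known results.

\begin{itemize}
\item[(V1)] A sequence of integral varifolds with locally equibounded mass and equibounded $\int|H_n|^2\,\mathrm{d}\mu_n$ subconverges to an integral varifold with $H\in L^2(\mu)$, and $H_n\mu_n\rightharpoonup H\mu$~\cite{All}.
\item[(V2)] If moreover the $n$-th varifold is associated with $E_n$ and $E_n\to E$ in $L^1_{\mathrm{loc}}$, then the limit is associated with $E$. This is the convergence of the corresponding flat chains mod $2$, proved in~\cite{Wh}.
\item[(V3)] The density exists at every point, and the blow-ups of $V$ subconverge to stationary integral cones with that density~\cite[Appendix A]{KS}.
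\item[(V4)] A stationary integral $2$-dimensional cone in $\R^3$ is the cone over a balanced network $\N$~\cite{AA}. Its density at the origin is $\ell(\N)/2\pi$, and by monotonicity this is at least its density at any other point.
\end{itemize}

We also recall that $\W(\Sigma)$, for a closed surface $\Sigma$, is invariant under the M\"obius maps that send no point of $\Sigma$ to infinity. Finally, Simon's identity~\cite{Sim} states that for every $\rho>0$
\begin{equation}\label{eq:simon}
\frac{\mathcal{H}^2(\Sigma\cap B_\rho)}{\rho^2}+\int_{\Sigma\setminus B_\rho}\Big|\frac H4+\frac{x^\perp}{|x|^2}\Big|^2
=\frac1{16}\int_{\Sigma\setminus B_\rho}|H|^2-\frac1{2\rho^2}\int_{\Sigma\cap B_\rho}\langle H,x\rangle\,.
\end{equation}
By the Cauchy--Schwarz inequality it implies
\begin{equation}\label{eq:area}
\mathcal{H}^2(\Sigma\cap B_\rho(x_0))\le C\rho^2\,\W(\Sigma)\qquad\text{for all }x_0\in\R^3,\ \rho>0\,.
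\end{equation}

\section{Compactness and lower bounds}\label{sec:compact}

\begin{prop}[Necessary condition]\label{prop:necessary}
Suppose that $\RW(E)<\infty$. Then there is an integral varifold $V$ associated with $E$ such that for every $x_0\in\R^3$
\begin{equation}\label{eq:liyau}
4\pi\,\Theta(x_0)+4\int\Big|\frac H4+\frac{(x-x_0)^\perp}{|x-x_0|^2}\Big|^2\,\mathrm{d}\mu\le\RW(E)\,.
\end{equation}
If $E$ has a tangent cone $K$ at $x_0$, then the link of $K$ is the odd part of a balanced network of length $2\pi\Theta(x_0)$. In particular $K$ is admissible.
\end{prop}

\begin{proof}
Take smooth sets $E_n\to E$ with $\W(\partial E_n)\to\RW(E)$. By~\eqref{eq:area}, (V1) and (V2), a subsequence of $\partial E_n$ converges to an integral varifold $V$ associated with $E$.

We may assume $x_0=0$. Let $\rho$ be such that $\mu(\partial B_\rho)=0$, and write~\eqref{eq:simon} for $\partial E_n$. The first and the last term pass to the limit. The second is lower semicontinuous, because the measures $(H_n/4+x^\perp/|x|^2)\mu_n$ converge weakly outside the origin. The third is at most $\W(\partial E_n)/4$. In the resulting inequality the last term is bounded by $C\|H\|_{L^2(\mu;B_\rho)}$, by~\eqref{eq:area}. Letting $\rho\to0$ gives~\eqref{eq:liyau}.

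By (V3) and (V4) a blow-up of $V$ at $x_0$ is the cone over a balanced network of length $2\pi\Theta(x_0)$. By (V2), applied to the rescalings of $V$ and $E$, this cone is associated with $K$.
\end{proof}

\begin{cor}\label{cor:12pi}
If $E$ has smooth edges and at least one edge, then $\RW(E)\ge12\pi$. Equality can hold only if $E$ is a lens.
\end{cor}

\begin{proof}
Assume $\RW(E)<\infty$, let $\Gamma$ be the union of the edges and let $x_0\in\Gamma$. The link at $x_0$ consists of two half great circles, leaving a point $p$ with unit tangents $e_1\neq\pm e_2$. Consider the network given by Proposition~\ref{prop:necessary}. Its total multiplicity at $p$ is even. It is not $2$, because $e_1+e_2\ne0$. It is not $4$, because $e_1+e_2+2e=0$ with $|e|=1$ forces $e_1=e_2$. So the cone over the network has density at least $3$ at $p$. By (V4) we get $\Theta(x_0)\ge3$, and~\eqref{eq:liyau} gives $\RW(E)\ge12\pi$.

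If equality holds, the integral in~\eqref{eq:liyau} vanishes for all $x_0\in\Gamma$. Let $\nu$ be a unit normal to the faces. Using a countable dense set of points $x_0$ and continuity, we find that for every $x$ in a face the number $\langle x-x_0,\nu(x)\rangle/|x-x_0|^2$ does not depend on $x_0\in\Gamma$. This means that $\Gamma$ lies on a sphere or plane tangent to $\partial E$ at $x$.

If $\Gamma$ lay on only one sphere or plane, this would contain all the faces, which is impossible at an edge. Hence $\Gamma$ is a circle. The spheres and the plane through $\Gamma$ foliate $\R^3\setminus\Gamma$, and every face is tangent to this foliation. Being connected and closed in $\R^3\setminus\Gamma$, each face is a whole bounded leaf. Exactly two faces meet along $\Gamma$, so $E$ is a lens.
\end{proof}

\section{Saddle towers}\label{sec:towers}

We write points of $\R^3$ as $(y,z)\in\R^2\times\R$, and $u^\perp$ is the counterclockwise rotation of $u\in\R^2$ by $\pi/2$.

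\begin{defn}[Tower]\label{def:tower}
Let $u_1,\dots,u_{2k}\in\R^2$ be unit vectors with zero sum, repetitions being allowed. A \emph{tower} with these directions is a properly embedded minimal surface $T$, invariant under $z\mapsto z+2\pi$, with the following property. For some $R>0$ it is the disjoint union of a \emph{core} contained in $\{|y|\le2R\}$ and of $2k$ \emph{wings}
\[
\big\{(su_j+f_j(s,z)u_j^\perp,\,z)\;\big|\;s>R,\ z\in\R\big\}\,,
\]
where, for some constants $\bar f_j$, the functions $f_j-\bar f_j$ and all their derivatives are $O(e^{-s/2})$.

A family of towers $T_a$ is \emph{smooth} if it is parametrized smoothly in $a$, and the decay holds locally uniformly in $a$ and also for the derivatives with respect to $a$.
\end{defn}

By increasing $R$ we can make $\sup|f_j|/R$ as small as we wish. The vectors $u_j$, in cyclic order, are the sides of a convex polygon.

\begin{thm}[Karcher~\cite{Kar}, P\'erez--Traizet~\cite{PT}]\label{thm:karcher}
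Let $u_1,\dots,u_{2k}$ be unit vectors with zero sum, not all parallel. If $k\ge3$, assume that their polygon is not a parallelogram with sides $1$ and $k-1$. Then there is a tower with these directions.
\end{thm}

These surfaces are conjugate to Jenkins--Serrin graphs~\cite{JS} over the polygon. Their ends are of Scherk type, that is, the Weierstrass forms have simple poles there, and this gives the exponential decay as in Step~1 below. The theorem applies in particular when the directions are not all parallel and each occurs at least twice.

In two cases we need smooth dependence on the directions, which we check directly. For $a\in(0,\frac\pi2)$ let $\beta=\beta(a)\in(\frac\pi3,\frac\pi2)$ be defined by $\cos a=2\cos\beta$. Consider the following families of directions:
\begin{itemize}
\item[(X)] the four vectors $(\pm\cos a,\pm\sin a)$;
\item[(K)] the vectors $(\cos a,\pm\sin a)$, once each, and $(-\cos\beta,\pm\sin\beta)$, twice each.
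\end{itemize}

\begin{lem}\label{lem:families}
For each of \textup{(X)} and \textup{(K)} there is a smooth family of towers $T_a$, $a\in(0,\frac\pi2)$.
\end{lem}

\begin{proof}
\emph{Step 1.} List the directions in counterclockwise order. Suppose that $\zeta_1<\dots<\zeta_{2k}$ are real numbers, depending smoothly on $a$, such that identically in $\zeta$
\begin{equation}\label{eq:conformal}
\Big(\sum_j\frac{(u_j)_1}{\zeta-\zeta_j}\Big)^2+\Big(\sum_j\frac{(u_j)_2}{\zeta-\zeta_j}\Big)^2=\Big(\sum_j\frac{(-1)^j}{\zeta-\zeta_j}\Big)^2\,.
\end{equation}
Then the formulas
\[
y(\zeta)=-\sum_ju_j\log|\zeta-\zeta_j|\,,\qquad z(\zeta)=\sum_j(-1)^j\arg(\zeta-\zeta_j)
\]
define a proper conformal harmonic map from the Riemann sphere minus the points $\zeta_j$ to $\R^2\times(\R/2\pi\Z)$. We claim that its image lifts to a tower.

Near $\zeta_j$ let $s=\langle y,u_j\rangle$. Then $\exp(-s+i(-1)^jz)$ is $\zeta-\zeta_j$ times a smooth nonvanishing function, so it is a smooth local coordinate. The function $\langle y,u_j^\perp\rangle$ is smooth at $\zeta_j$. It is therefore a smooth function of $(a,e^{-s}\cos z,e^{-s}\sin z)$, which gives the wings and their decay.

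On the real axis $z$ takes alternately the values $0$ and $\pi$. So the upper half-plane is mapped into $\{0<z<\pi\}$ and, by symmetry, the lower one into $\{-\pi<z<0\}$. By the Hopf lemma the map is an immersion along the real axis, including $\infty$.

Next we show that $y$ is injective on the upper half-plane, by a variant of Krust's argument. For $e\in\R^2\setminus\{0\}$ let
\[
\Phi_e(\zeta)=\sum_j\gamma_j\log(\zeta-\zeta_j)\,,\qquad\gamma_j=\langle u_j,e\rangle\,.
\]
The $\gamma_j$ have zero sum, are not all zero, and change sign twice in cyclic order. After an automorphism of the half-plane, under which $\Phi_e$ keeps its form up to an additive constant, we may assume that $\zeta_j\neq0$ and $\gamma_j\zeta_j\ge0$ for all $j$. Then
\[
\zeta\,\Phi_e'(\zeta)=\sum_j\frac{\gamma_j\zeta_j}{\zeta-\zeta_j}
\]
has negative imaginary part. Thus $\Phi_e$, as a function of $\log\zeta$, is defined on a convex strip and has derivative with negative imaginary part. It is therefore injective and has no critical points. Since $\langle y,e\rangle=-\operatorname{Re}\Phi_e$, our map is an immersion. If $y(\zeta)=y(\zeta')$, choose $e\ne0$ with $\operatorname{Im}\Phi_e(\zeta)=\operatorname{Im}\Phi_e(\zeta')$, which is one linear condition on $e$. Then $\Phi_e(\zeta)=\Phi_e(\zeta')$, so $\zeta=\zeta'$.

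It remains to exclude that two sheets meet at a point of a plane $\{z\in\pi\Z\}$. Both are symmetric with respect to this plane and orthogonal to it, and they are disjoint outside it. If they were transversal, they would meet along a curve orthogonal to the plane. If they were tangent, by symmetry one would lie on one side of the other, and they would coincide by the maximum principle. Both are impossible, and the claim is proved.

\emph{Step 2.} We solve~\eqref{eq:conformal} with the points $\pm r_1,\dots,\pm r_k$, where $0<r_1<\dots<r_k$, assigning to $\pm r_j$ the direction $(c_j,\pm d_j)$. Here $(c_1,d_1)=(\cos a,\sin a)$. The other pairs are $(-\cos a,\sin a)$ in case (X), where $k=2$, and $(-\cos\beta,\sin\beta)$ in case (K), where $k=3$. Let $\epsilon_j=(-1)^{j-1}$, $v=\zeta^2$ and
\[
A^\pm(v)=\sum_{j=1}^k\frac{(\epsilon_j\pm d_j)r_j}{v-r_j^2}\,,\qquad B(v)=\sum_{j=1}^k\frac{c_j}{v-r_j^2}\,.
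\]
Equation~\eqref{eq:conformal} reads $A^+A^--vB^2=0$. Since $c_j^2+d_j^2=1$, the double poles cancel, and the left-hand side is $Q(v)/\prod_j(v-r_j^2)$ for a polynomial $Q$. Since $\sum_jc_j=0$, we have $vB^2=O(v^{-3})$ at infinity. Hence $Q$ is constant if $k=2$, and also if $k=3$ and
\begin{equation}\label{eq:r1}
\sum_j(\epsilon_j-d_j)\,r_j=0\,.
\end{equation}
Moreover $Q(0)=0$ provided that
\begin{equation}\label{eq:r2}
\sum_j(\epsilon_j-d_j)/r_j=0\,.
\end{equation}

In case (X) we take $r_1=1-\sin a$ and $r_2=1+\sin a$. In case (K) put $m_1=1-\sin a$, $m_2=1+\sin\beta$ and $m_3=1-\sin\beta$. These numbers are positive, and $m_2>m_1+m_3$ because $\beta>\pi/3$. So there is a unique $\varrho>1$, smooth in $a$, with $(m_1+m_3\varrho)(m_1+m_3/\varrho)=m_2^2$. We take
\[
r_1=\frac{m_2}{m_1+m_3\varrho}\,,\qquad r_2=1\,,\qquad r_3=\varrho\, r_1\,.
\]
Then $m_1r_1+m_3r_3=m_2=m_1/r_1+m_3/r_3$, which is~\eqref{eq:r1} and~\eqref{eq:r2}. As $m_2>m_1+m_3$, these equalities also give $r_1<1<r_3$.
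\end{proof}

\section{Relaxation}\label{sec:relax}

\subsection{Insertion of the towers}

We carry out one construction in two situations. In both we have a union $S$ of \emph{edges} and of two-sided \emph{faces} with positive integer multiplicities, and $S$ is a smooth embedded surface away from the edges. Near each edge there are coordinates $(y,t)\in\R^2\times\R$ in which the edge is $\{y=0\}$ and the faces, repeated according to multiplicity, are
\begin{equation}\label{eq:faces}
y=su_j+g_j(s,t)u_j^\perp\,,\qquad0<s<2s_0\,.
\end{equation}
Here $u_j=u_j(a(t))$ are the directions of a smooth family of towers $T_a$. The functions $g_j$ are smooth up to $s=0$ and are $O(s^2)$, and $g_i=g_j$ whenever $u_i=u_j$.

\smallskip

\emph{Situation I: closed edges.} The set $S$ is compact and its edges are finitely many disjoint smooth closed curves. Each edge $\Gamma$ is parametrized on $\R/2\pi\Z$ with constant speed $\kappa$. The coordinates are $x=\Gamma(t)+\kappa(y_1n_1(t)+y_2n_2(t))$ for a periodic orthonormal normal frame, the function $a(t)$ is smooth and periodic, and the directions are of type (X) or (K).

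\smallskip

\emph{Situation II: cones.} The set $S$ is the cone, without the origin, over a balanced network whose multiplicities are all at least two. The \emph{nodes} are the points near which the support of the network is not a single arc, and we assume that the total multiplicity at each node is even. The edges are the rays through the nodes $p$, with coordinates $x=e^t\exp_p(y)$, where $\exp_p$ is the exponential map of $\Sph$. Here $g_j=0$, there is no dependence on $a$, and the towers are given by Theorem~\ref{thm:karcher}. In this situation all estimates are meant at scale $|x|$: curvatures are multiplied by $|x|$ and the area element by $|x|^{-2}$.

\smallskip

In both situations the Euclidean metric, written in the coordinates $(y,t)$, is a multiple of the standard one at $y=0$, with uniform smooth bounds nearby. We choose $s_0$ small. For each face we fix a tubular parametrization $N(x,b)$, where $x$ is in the face, $|b|$ is small and $N(x,0)=x$. We ask that near each edge it is given by $y=su_j+(g_j\pm b)u_j^\perp$. In Situation II we also ask that $N(rx,b)=rN(x,b)$ and $|N(x,b)|=|x|$.

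Let $\lambda(t)>0$ and $z(t)$ satisfy
\begin{equation}\label{eq:lambda}
z'=1/\lambda\,,\qquad|\lambda'|+|\lambda''|\le M\lambda
\end{equation}
for a fixed $M$. In Situation I we always take $\lambda=1/n$ and $z=nt$, with $n\in\mathbb{N}$. In Situation II we regard $\lambda$ as a function of $t=\log|x|$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,3R]$ and to $1$ on $[4R,\infty)$. Let $\eta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,s_0/2]$ and to $0$ on $[s_0,\infty)$. We define a surface $\Sigma$ as the union of the following pieces.
\begin{itemize}
\item The \emph{cores}: the points $(y,t)$ such that $(y/\lambda(t),z(t))$ lies in the core of $T_{a(t)}$.
\item The \emph{wings}: the graphs $y=su_j+w_ju_j^\perp$ for $R\lambda<s\le s_0$, where
\[
w_j=\chi(s/\lambda)\,g_j+\lambda\,\eta(s)\,f_j\big(a(t),s/\lambda,z(t)\big)+\lambda\,(1-\eta(s))\,b_j\,.
\]
\item Over the rest of a face of multiplicity $m$, the $m$ sheets $N(x,i\lambda)$, $i=1,\dots,m$.
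\end{itemize}
The $m$ functions $f_j$ belonging to one face are strictly ordered, since their graphs are disjoint. The corresponding constants $b_j$ are $1,\dots,m$ or $-1,\dots,-m$, according to the sign in $N$, arranged in the same order.

\begin{lem}\label{lem:gluing}
There are $\lambda_0,C>0$, depending only on $M$ and on the choices made for $S$, such that where $\lambda\le\lambda_0$ the surface $\Sigma$ is smooth and embedded and the following holds.
\begin{itemize}
\item[i)] On the cores $|H|\le C$, the second fundamental form satisfies $|A|\le C/\lambda$, and the area is at most $C\lambda$ per unit length of $t$.
\item[ii)] The rest of $\Sigma$ consists of graphs with bounded gradient over the faces. If $H_S$ is the mean curvature of the face, then
\[
|H-H_S|\le C\big(\lambda+e^{-s/4\lambda}\big)\,,\qquad|A|\le C\big(1+\lambda^{-1}e^{-s/2\lambda}\big)\,,
\]
where the exponential terms are present only on the wings.
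\end{itemize}
\end{lem}

\begin{proof}
Fix $t_0$, let $\lambda_*=\lambda(t_0)$, and use the variables $Y=y/\lambda_*$ and $Z=(t-t_0)/\lambda_*$. By~\eqref{eq:lambda}, on bounded sets and up to errors $O(\lambda_*)$ in $C^2$, we have
\[
y/\lambda(t)=Y\,,\qquad z(t)=z(t_0)+Z\,,\qquad a(t)=a(t_0)\,.
\]
The rescaled metric differs from a constant multiple of the standard one by $O(\lambda_*)$ in $C^1$. In $\{|Y|\le\frac52R\}$ the cutoffs are not active, so there $\Sigma$ is an $O(\lambda_*)$ perturbation of a translate of $T_{a(t_0)}$. It is thus smooth and embedded, and its rescaled mean curvature is $O(\lambda_*)$. This proves i).

Wings with different directions are disjoint, because $|w_j|/s$ is small. Wings with the same direction are strictly ordered, because a convex combination of equally ordered tuples is ordered. They join the sheets smoothly at $s=s_0$. So $\Sigma$ is embedded. On the sheets ii) is clear, since they are $O(\lambda)$-close to the face in $C^2$.

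On a wing drop the index $j$, and put $\psi=w-g$ and $\omega=\lambda+e^{-s/4\lambda}$. Let $Df$ and $D^2f$ be the derivatives of $f$ in its last two variables, evaluated at $(a(t),s/\lambda,z(t))$. The function $(1-\chi)g$ is supported in $\{s\le4R\lambda\}$, and its derivatives of order $i\le2$ are $O(\lambda^{2-i})$. Together with~\eqref{eq:lambda} and the decay of $f-\bar f$, this gives
\begin{equation}\label{eq:psi}
\psi=O(\lambda)\,,\qquad D\psi=Df+O(\lambda)\,,\qquad D^2\psi=\lambda^{-1}D^2f+O(\omega)\,.
\end{equation}
The bounds on the gradient and on $A$ follow.

The mean curvature of the graph of $w$ has the form $\mathsf{a}[w]:D^2w+\mathsf{b}[w]$, where $\mathsf{a}[w]$ and $\mathsf{b}[w]$ are smooth functions of $(s,t,w,Dw)$. For $s=w=0$ the matrix $\mathsf{a}$ is a multiple of the coefficient matrix $\mathsf{a}_0(Dw)$ of the Euclidean minimal surface operator, and $\mathsf{a}_0(Df):D^2f=0$. Since $|w|+|Dw-Df|\le C(s+\lambda)$, we obtain
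\[
\big|\mathsf{a}[w]:\lambda^{-1}D^2f\big|\le C(s+\lambda)\lambda^{-1}e^{-s/2\lambda}\le C\omega\,.
\]
Finally
\[
H-H_S=\mathsf{a}[w]:D^2\psi+(\mathsf{a}[w]-\mathsf{a}[g]):D^2g+\mathsf{b}[w]-\mathsf{b}[g]\,,
\]
and by~\eqref{eq:psi} this is $O(\omega)$.
\end{proof}

\subsection{Sets with edges}

\begin{prop}[Recovery sequence along closed edges]\label{prop:closed}
Let $S$ be as in Situation~I, with faces $S_i$ of multiplicity $m_i$. Let $E$ be a bounded set such that $\chi_E$ is locally constant outside $S$ and jumps exactly across the faces of odd multiplicity. Then there are smooth sets $E_n\to E$ in $L^1$, with uniformly bounded area and mean curvature, whose boundaries converge to $S$ in Hausdorff distance and satisfy
\[
\W(\partial E_n)\to\sum_im_i\,\W(S_i)\,.
\]
\end{prop}

\begin{proof}
With $\lambda=1/n$ and $z=nt$ the construction is $2\pi$-periodic in $t$. For large $n$ it gives a closed embedded surface $\Sigma_n=\partial E_n$. The bounds and the convergence of the energy follow from Lemma~\ref{lem:gluing} and dominated convergence. A short segment that crosses $S_i$ transversally meets $\Sigma_n$ exactly $m_i$ times, for $n$ large. Since $\Sigma_n$ converges to $S$, it follows that $\chi_{E_n}\to\chi_E$ outside $S$, and hence in $L^1$.
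\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Let $\Gamma$ be an edge of $E$. Since $\partial E$ is orientable, the conormals $e_1,e_2$ of the two faces are globally defined along $\Gamma$. Choose the normal frame so that they are $(\cos a(t),\pm\sin a(t))$, with $a(t)\in(0,\frac\pi2)$. Near $\Gamma$ the faces then lie in $\{y_1>0\}$. For small $\delta>0$ attach to $\Gamma$ the annulus
\[
y=\delta\big(-\cos\beta(a(t))\sin\sigma,\ \sin\beta(a(t))\sin\sigma\cos\sigma\big)\,,\qquad\sigma\in(0,\pi)\,,
\]
with multiplicity two. Its cross section is an embedded loop in $\{y_1<0\}$, and its two conormals along $\Gamma$ are $(-\cos\beta,\pm\sin\beta)$. Doing this at every edge we are in Situation~I, with directions (K). Proposition~\ref{prop:closed} gives the first statement.

By Corollary~\ref{cor:12pi} it remains to show that $\RW(E)\le12\pi$ for a lens $E$, with edge $\Gamma$. This time we attach, with multiplicity two, the two leaves of the foliation by spheres through $\Gamma$ that have conormals $(-\cos\beta,\pm\sin\beta)$. We may assume that neither is the unbounded planar leaf, by perturbing the lens and using lower semicontinuity. A leaf whose conormal forms the angle $\varphi$ with the inward radial direction has energy $2\pi(1-\cos\varphi)$. The six conormals have zero sum, so the total energy is $6\cdot2\pi$. Proposition~\ref{prop:closed} concludes the proof.
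\end{proof}

Let $\mathcal{A}$ be the class of $L^1$ limits of smooth sets that lie in a fixed ball and have uniformly bounded Willmore energy. By~\eqref{eq:area} their areas are uniformly bounded too.

\begin{cor}[Symmetric differences]\label{cor:xor}
For bounded measurable sets $\RW(E\triangle E')\le\RW(E)+\RW(E')$. Moreover $\mathcal{A}$ is closed under symmetric differences.
\end{cor}

\begin{proof}
Let first $E,E'$ be smooth sets with transversal boundaries. Along each intersection curve, the conormal of $\partial E$ pointing into $E'$ and the conormal of $\partial E'$ pointing into $E$ are globally defined. So $S=\partial E\cup\partial E'$ is in Situation~I, with directions (X). By Proposition~\ref{prop:closed}, $E\triangle E'$ is a limit of smooth sets whose boundaries converge to $S$ and whose energies converge to $\W(\partial E)+\W(\partial E')$. In general we approximate $E$ and $E'$ by smooth sets, make the boundaries transversal by small translations, and take a diagonal sequence.
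\end{proof}

\subsection{Polyhedra}

\begin{prop}[Recovery sequence for a cone]\label{prop:cone}
Let $S$ be as in Situation~II. There are closed embedded surfaces $\Sigma_n$ with $\sup_n\W(\Sigma_n)<\infty$ and the following property. On every compact subset of $\R^3\setminus\{0\}$, for $n$ large, $\Sigma_n$ is a surface as in Lemma~\ref{lem:gluing}, with $\lambda\to0$ uniformly as $n\to\infty$.
\end{prop}

\begin{proof}
Fix a smooth function $h>0$ with $h(t)=e^{|t|}$ for $|t|\ge1$. Set
\[
\eps_n=\frac1{2\pi n}\int_\R\frac{\mathrm{d}t}{h}\,,\qquad\lambda(t)=\eps_nh(t)\,,\qquad z(t)=\int_{-\infty}^t\frac{\mathrm{d}t'}{\lambda(t')}\,.
\]
Then~\eqref{eq:lambda} holds with $M$ independent of $n$. For $n$ large we have $\lambda\le\lambda_0$ on $[-L_n,L_n]$, where $L_n=\log(\lambda_0/\eps_n)\to\infty$. We perform the construction in the shell $\{e^{-L_n}<|x|<e^{L_n}\}$. The faces are flat, so Lemma~\ref{lem:gluing} and scale invariance bound the Willmore energy in this shell by
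\[
C\int_{-L_n}^{L_n}\Big(\lambda+\int_0^{s_0}e^{-s/2\lambda}\,\mathrm{d}s\Big)\mathrm{d}t\le C\int_{-L_n}^{L_n}\lambda\,\mathrm{d}t\le C\,.
\]

For $t\le-1$ we have $\lambda=\lambda_0e^{-(t+L_n)}$ and $z=1/\lambda$. For $t\ge1$ we have $\lambda=\lambda_0e^{t-L_n}$ and $z=2\pi n-1/\lambda$. Hence in each of the regions $\{-L_n<t<-L_n+1\}$ and $\{L_n-1<t<L_n\}$ our surface is a dilation of a surface that does not depend on $n$.

Cut each of these two fixed surfaces along a transversal sphere centred at the origin. The cut consists of finitely many disjoint simple closed curves. We close the surface smoothly with disjoint discs, inside the sphere in the first case and outside it in the second. By scale invariance the energy of the discs is independent of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Clearly ii) implies i), and i) implies iii) by Proposition~\ref{prop:necessary}. Assume iii). We show that $P\in\mathcal{A}$.

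\emph{Step 1: decomposition into cones.} We use the Brianchon--Gram formula modulo $2$. Let $\Delta$ be a tetrahedron and $h_1,\dots,h_4$ the characteristic functions of the half-spaces that define it. Expanding $\prod_i(1-h_i)=0$, we see that $\chi_\Delta=\prod_ih_i$ is congruent modulo $2$ to the sum of the products over the proper subsets of $\{1,\dots,4\}$. These products are the characteristic functions of the tangent cones of $\Delta$ along its faces of all dimensions, $\Delta$ itself included.

Now triangulate $P$. For every simplex $\sigma$ choose a point $x_\sigma$ in its relative interior, and let $K_\sigma$ be the tangent cone of $P$ at $x_\sigma$, placed with apex at $x_\sigma$. Summing over the tetrahedra we obtain
\begin{equation}\label{eq:gram}
\chi_P\equiv\sum_\sigma\chi_{K_\sigma}\pmod 2\qquad\text{almost everywhere.}
\end{equation}

By iii) and Remark~\ref{rem:halfcircle}, the link of each $K_\sigma$ is the odd part of a balanced network. Adding twice every great circle that contains one of its arcs, we may assume that all multiplicities are at least two. The total multiplicity at each node is even, because the odd part bounds a region. Let $S_\sigma$ be the cone over this network with apex $x_\sigma$, and let $\Sigma_n^\sigma$ be given by Proposition~\ref{prop:cone}. If the link is empty we take these sets to be empty.

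\emph{Step 2: moving the cones away from infinity.} Let $\mathcal{L}$ be the finite union of the lines containing edges of the cones $S_\sigma$. Choose $\rho$ so that $B_\rho$ contains $\overline P$ and all the crossing points of these lines. In the shell $U=\{\rho\le|x|\le5\rho\}$ the set $\mathcal{L}$ consists of disjoint segments. We construct a diffeomorphism $\Psi$ of $\R^3\cup\{\infty\}$ such that:
\begin{itemize}
\item[a)] $\Psi$ is the identity on $B_\rho$, and coincides with a M\"obius map $\mathfrak m$ on $\{|x|\ge5\rho\}$;
\item[b)] $\Psi(q)=\infty$ for a point $q\in\R^3$ with $|q|>5\rho$ that lies on none of the cones $S_\sigma$;
\item[c)] $\mathrm{d}\Psi$ is conformal at the points of $\mathcal{L}\cap U$.
\end{itemize}
Let $J(x)=x/|x|^2$. Let $\phi$ be a cutoff equal to $1$ on $B_{1/(4\rho)}$ and supported in $B_{1/(2\rho)}$. For $q$ outside the cones set $\Psi_0=J\circ(\mathrm{id}-\phi\,J(q))\circ J$. If $|q|$ is large, $\Psi_0$ is a diffeomorphism, it is the identity on $B_{2\rho}$, it is a M\"obius map outside $B_{4\rho}$, and $\Psi_0(q)=\infty$. Moreover $\Psi_0\to\mathrm{id}$ smoothly on $U$ as $|q|\to\infty$.

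Along a segment $\gamma(t)$ of $\mathcal{L}\cap U$ fix a constant orthonormal basis whose first vector is $e=\gamma'$. Apply the Gram--Schmidt process to its image under $\mathrm{d}\Psi_0$, and multiply by $|\mathrm{d}\Psi_0e|$. This defines a conformal matrix $G(t)$ close to the identity, with $G(t)e=\mathrm{d}\Psi_0e$, and equal to $\mathrm{d}\Psi_0$ wherever the latter is conformal. For $y\perp e$ put
\[
\Psi(\gamma(t)+y)=\Psi_0(\gamma(t)+y)+\phi_0(|y|)\big(G(t)-\mathrm{d}\Psi_0(\gamma(t))\big)y\,,
\]
where $\phi_0$ is a fixed cutoff with small support, equal to $1$ near $0$. Elsewhere put $\Psi=\Psi_0$. For $|q|$ large this is a diffeomorphism satisfying a), b) and c).

\emph{Step 3: conclusion.} Fix $\sigma$ and write $\Sigma_n=\Sigma_n^\sigma$. For large $n$ these surfaces avoid a fixed neighbourhood of $q$, so the surfaces $\Psi(\Sigma_n)$ lie in a fixed ball. We claim that their energy is bounded.

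The part of $\Sigma_n$ in $B_\rho$ is unchanged. The image of the part outside $B_{5\rho}$ has energy at most $\W(\mathfrak m(\Sigma_n))=\W(\Sigma_n)$. In $U$, the mean curvature of the image is an affine function of $A_{\Sigma_n}$, whose coefficients depend smoothly on the normal and on the derivatives of $\Psi$. Where $\mathrm{d}\Psi$ is conformal its linear part is a multiple of the trace. By c) we get
\[
|H_{\Psi(\Sigma_n)}|\le C\big(1+|H_{\Sigma_n}|+\operatorname{dist}(x,\mathcal{L})\,|A_{\Sigma_n}|\big)\qquad\text{in }U\,.
\]
The right-hand side is bounded by Lemma~\ref{lem:gluing}, and the area of $\Sigma_n\cap U$ is bounded by~\eqref{eq:area}. The claim follows.

Let $\widetilde K_\sigma$ be the one of $K_\sigma$ and its complement that does not contain $q$. Counting crossings as in Proposition~\ref{prop:closed}, we see that the smooth sets bounded by $\Psi(\Sigma_n)$ converge in $L^1$ to $\Psi(\widetilde K_\sigma)$. Hence $\Psi(\widetilde K_\sigma)\in\mathcal{A}$. By~\eqref{eq:gram} the symmetric difference of all the $\widetilde K_\sigma$ is $P$ or its complement. It misses a neighbourhood of $q$, so it is $P$. Corollary~\ref{cor:xor} now gives $P=\Psi(P)\in\mathcal{A}$.
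\end{proof}

\section{Admissible cones}\label{sec:arith}

\subsection{A dense family of admissible arcs}

\begin{lem}\label{lem:arcs}
Every great circle arc with length in $\Z\theta_0+\Z\pi$ is admissible, and this subgroup is dense in $\R$.
\end{lem}

\begin{proof}
Consider a tetrahedron with five edges of length $2$ and one edge of length $1$. The two faces through the short edge have height $\sqrt{15}/2$ over it. Hence the dihedral angle at this edge has cosine $1-4/(2\cdot\frac{15}{4})=\frac7{15}$, that is, it equals $\theta_0$.

Join the outer unit normals of any two faces by the shortest arc, with multiplicity equal to the length of their common edge. At the normal of a face, the unit tangents of these arcs are the outer conormals of the sides of that face. Weighted with the lengths of the sides they add up to zero. So the network is balanced, and its odd part is a single arc of length $\pi-\theta_0$.

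Admissibility is preserved by rotations and by symmetric differences. Hence the signed lengths of the paths along a great circle whose odd part is admissible form a subgroup of $\R$. It contains $\pi-\theta_0$ and, by Remark~\ref{rem:halfcircle}, also $\pi$. Finally $\theta_0/\pi$ is irrational, because $2\cos\theta_0=\frac{14}{15}$ is not an algebraic integer.
\end{proof}

\subsection{An integrality property of networks}

In this subsection $\|\cdot\|$ is a non-archimedean absolute value on $\C$, so that $\|a+b\|\le\max\{\|a\|,\|b\|\}$. Its valuation ring $\OO=\{a\in\C\mid\|a\|\le1\}$ contains $\Z$. On vectors $\|\cdot\|$ denotes the maximum over the coordinates. We identify the tangent plane of $\Sph$ at the north pole $e_3$ with $\C$.

\begin{prop}\label{prop:integrality}
Let $\N$ be a network that is balanced except possibly at $e_3$ and at the points
\[
q_j=(\sin\vartheta_j\cos\varphi_j,\ \sin\vartheta_j\sin\varphi_j,\ \cos\vartheta_j)\,,\qquad0<\vartheta_j<\pi\,,\quad j=1,\dots,l\,,
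\]
where $l\ge1$. Let $F\in\C$ be its imbalance at $e_3$, and put $t_j=\tan(\vartheta_j/2)$ and $\omega_j=e^{i\varphi_j}$. Then
\begin{equation}\label{eq:integrality}
\|F\|\cdot\min_j\,\min\big\{\|t_j/\omega_j\|,\ \|1/(t_j\omega_j)\|\big\}\le1\,.
\end{equation}
\end{prop}

The proof uses an odd function on the sphere that is not linear, but is linear modulo $\OO^3$ on every great circle.

\begin{proof}
Let $c$ be a number of least absolute value among the $t_j^{\pm1}/\omega_j$. On $\C^3\supset\R^3$ we use the coordinates
\[
X=(X_+,X_0,X_-)=\big(c(x_1+ix_2),\ x_3,\ c^{-1}(x_1-ix_2)\big)\,,
\]
in which $x_1^2+x_2^2+x_3^2=X_+X_-+X_0^2$. We write $X\equiv X'$ if $X-X'\in\OO^3$. Define
\[
\Omega(X):=\begin{cases}X&\text{if }\|X_+\|>\max\{1,\|X_-\|\}\,,\\0&\text{otherwise.}\end{cases}
\]
Then $\Omega(-X)=-\Omega(X)$, and $X\equiv X'$ implies $\Omega(X)\equiv\Omega(X')$.

The isotropic vectors are those of the form $I(\xi)=(\xi_1^2,\xi_1\xi_2,-\xi_2^2)$ with $\xi\in\C^2$. For the complex bilinear scalar product,
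\begin{equation}\label{eq:spinor}
\langle I(\xi),I(\xi')\rangle=-\tfrac12(\xi\wedge\xi')^2\,,\qquad\text{where }\ \xi\wedge\xi'=\xi_1\xi_2'-\xi_2\xi_1'\,.
\end{equation}
We call $\xi$, and the line spanned by $I(\xi)$, \emph{inner} if $\|\xi_2\|<\|\xi_1\|$. Then $\Omega(X)\equiv X$ on an inner line, and $\Omega(X)=0$ on any other isotropic line.

For $p\in\Sph$ the complexification of $p^\perp$ is the direct sum of two isotropic lines. Let $\Lambda_p$ be the linear map on it given by the sum of the projections onto those of the two lines that are inner. We claim that
\begin{equation}\label{eq:claim}
\Omega(w)\equiv\Lambda_p(w)\qquad\text{for every unit vector }w\perp p\,.
\end{equation}
Write $w=I(\xi)+I(\xi')$ along the two lines, with $\|\xi\|\ge\|\xi'\|$. Since $\langle w,w\rangle=1$, formula~\eqref{eq:spinor} gives $\|\xi\wedge\xi'\|=1$.

Suppose that exactly one of $\xi,\xi'$ is inner. Then one of the two terms of $\xi\wedge\xi'$ strictly dominates the other, and $\|\xi\|\,\|\xi'\|=\|\xi\wedge\xi'\|=1$. So $\|\xi'\|\le1$ and $I(\xi')\equiv0$. Hence $\Omega(w)\equiv\Omega(I(\xi))\equiv\Lambda_p(w)$.

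Suppose that both are inner, or that neither is. Then there is an index $k$ with $\|\xi_k\|=\|\xi\|$ and $\|\xi'_k\|=\|\xi'\|$. Write $\xi'=b\xi+\tau$ with $b=\xi_k'/\xi_k\in\OO$, so that $\tau_k=0$ and $\|\tau\|\le\|\xi\|$. We have $\|\xi\|\,\|\tau\|=\|\xi\wedge\tau\|=1$, and therefore $\|\tau\|\le1$. Expanding $I(b\xi+\tau)$ we find $w\equiv(1+b^2)I(\xi)$. Thus $\Omega(w)\equiv w$ if both are inner, and $\Omega(w)\equiv0$ if neither is. This proves~\eqref{eq:claim}.

Now consider an arc of $\N$ with endpoints $p,p'$ and inward unit tangents $e,e'$. Then $p\times e=-p'\times e'$. Since $\Omega$ is odd, the sum of $\Omega(p\times e)$ over all the ends of all the arcs, with multiplicity, is zero. We group the terms according to $p$ and apply~\eqref{eq:claim}. As the multiplicities are integers, we obtain
\begin{equation}\label{eq:sum}
\sum_p\Lambda_p(p\times F_p)\equiv0\,.
\end{equation}

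The balanced points do not contribute to this sum. The isotropic lines in $q_j^\perp$ are spanned by the vectors $\partial_\vartheta q_j\mp i\,\partial_\varphi q_j/\sin\vartheta_j$, for which
\[
X_+=c\,\omega_j(\cos\vartheta_j\pm1)\,,\qquad X_0=-\sin\vartheta_j\,.
\]
On these lines $\|\xi_2/\xi_1\|=\|X_0/X_+\|=\|t_j^{\pm1}/(c\,\omega_j)\|\ge1$, by the choice of $c$. Neither is inner, so $\Lambda_{q_j}=0$. The isotropic lines in $e_3^\perp$ are spanned by $(1,0,0)$, which is inner, and by $(0,0,1)$, which is not. Therefore~\eqref{eq:sum} reduces to $(icF,0,0)\equiv0$, which is~\eqref{eq:integrality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
We use the fact that a non-archimedean absolute value on a subfield of $\C$ extends to $\C$.

Consider a vertex of a convex polyhedron. Its link is a convex spherical polygon with vertices $e_3,q_1,\dots,q_l$, after a rotation, where $q_1$ and $q_l$ are adjacent to $e_3$. Suppose that it is the odd part of a balanced network. Subtract the polygon from this network and divide all multiplicities by two. We obtain a network with integer multiplicities that is balanced away from the vertices of the polygon, and whose imbalance at $e_3$ is
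\[
F=-\tfrac12(\omega_1+\omega_l)\,.
\]
So~\eqref{eq:integrality} must hold for this $F$ and every non-archimedean absolute value.

\smallskip

i) For the cube we have $l=2$, $t_1=t_2=1$, $\omega_1=1$ and $\omega_2=i$. Take an extension of the $2$-adic absolute value, so that $\|2\|=\frac12$. The minimum in~\eqref{eq:integrality} equals $1$, while
\[
\|F\|^2=\|(1+i)^2/4\|=\|i/2\|=2\,.
\]
Hence the link is not admissible, and the energy is infinite by Theorem~\ref{thm:poly}.

\smallskip

ii) Suppose that the $2l$ numbers $t_j,\omega_j$ are algebraically independent over $\mathbb{Q}$. Define the absolute value of a rational polynomial in these numbers as the largest $2$-adic absolute value of its coefficients. By the Gauss lemma this is multiplicative, and it extends to $\C$. Then $\|t_j\|=\|\omega_j\|=1$ and $\|F\|=2$, contradicting~\eqref{eq:integrality}.

A nonzero polynomial in the $t_j$ and $e^{i\varphi_j}$ vanishes only on a null set of $(q_1,\dots,q_l)$, and there are countably many rational polynomials. Now fix a vertex and one edge issuing from it, and let the other edge vectors of the parallelepiped, or the other points of the $n$-tuple, vary. By Fubini's theorem the independence holds almost everywhere, and Theorem~\ref{thm:poly} applies.

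\smallskip

iii) By Lemma~\ref{lem:arcs} every link is a symmetric difference of admissible arcs, so the energy is finite by Theorem~\ref{thm:poly}. The face angles of a parallelepiped are the three angles between its edge vectors and their supplements. These three angles vary freely in an open subset of $\R^3$, so the density follows from that of $\Z\theta_0+\Z\pi$.
\end{proof}

\begin{rem}
Inequality~\eqref{eq:integrality} is sharp. Remove the simple arc from the network in Lemma~\ref{lem:arcs} and halve the other multiplicities. Then $l=1$, $F=-\omega_1/2$ and $t_1=\sqrt{11}/2$. For a $2$-adic absolute value we get equality.
\end{rem}

\section{Side remarks}\label{sec:side}

\begin{rem}[The functional with an area term]
Our recovery sequences have bounded area. Hence all the statements on the finiteness of $\RW$ hold as well for the relaxation of $\int_{\partial E}(1+|H|^2)$, the direct analogue of the energies in~\cite{BDP,DPP}. By Theorem~\ref{thm:edges}, sets with smooth edges also have finite relaxed energy for $\int_{\partial E}(1+|H|^p)$, for every $p\ge1$.
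\end{rem}

\begin{rem}[Other singular points]
Proposition~\ref{prop:necessary} applies to arbitrary sets. A set with a point whose tangent cone is an octant, or a circular cone other than a half-space, has infinite relaxed energy, whatever its shape elsewhere. The same proposition shows that $\RW(P)$ is at least twice the least length of a balanced network whose odd part is the link of a given vertex of $P$.
\end{rem}

\begin{rem}[Open questions]
We do not know whether the energy spent at the vertices in Proposition~\ref{prop:cone} can be made arbitrarily small. This is needed to pass from finiteness to an exact formula. We have also not proved that admissibility is sufficient for vertices with curved faces. Finally, Lemma~\ref{lem:arcs} and Proposition~\ref{prop:integrality} do not decide the admissibility of every cone. For instance they leave open the case of the regular tetrahedron. By Lemma~\ref{lem:arcs} it is a limit of tetrahedra with four congruent faces and finite relaxed energy.
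\end{rem}

\end{document}
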